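\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Irreducible homomorphisms from finite index subgroups\\ of surface braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a possibly punctured surface of genus at least two, and let $T$ be any hyperbolic surface of finite type. We prove that an irreducible homomorphism from a finite index subgroup of $B_n(S)$ to $B_m(T)$ either factors through a Fuchsian group or is obtained by lifting strands along a branched covering. The numbers $m$ and $n$ are arbitrary, and the bound on the genus is sharp. We then describe every homomorphism $PB_n(S)\to PB_m(T)$ piece by piece. Chen's classification of the surjections $PB_n(S)\to PB_m(S)$ is a special case.
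\end{abstract}

\section{Introduction}
Surfaces in this paper are connected, orientable and of finite type, and $\bar S$ is the closed surface obtained by filling the punctures of $S$. Write $\PConf_n(S)$ and $\Conf_n(S)$ for the spaces of ordered and unordered $n$-tuples of distinct points of $S$. Their fundamental groups
\[
PB_n(S)=\pi_1(\PConf_n(S)),\qquad B_n(S)=\pi_1(\Conf_n(S))
\]
are the \emph{pure braid group} and the \emph{braid group} of $S$. Chen \cite{Chen} proved that in genus at least two, a surjection $PB_n(S)\to PB_m(S)$ is a forgetful homomorphism followed by an automorphism. We extend this theorem in three ways at once. The domain may be any finite index subgroup of $B_n(S)$, the target surface may differ from $S$, and the map need not be surjective.

Two definitions are needed. If $\chi(T)<0$, then $B_m(T)$ is a torsion-free subgroup of the mapping class group of $T-\{z_1,\dots,z_m\}$. A homomorphism to $B_m(T)$ is \emph{irreducible} if its image preserves no nonempty essential multicurve in this punctured surface. An image of finite index is irreducible.

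Next let $S=\bar S-P$, let $\Gamma<B_n(S)$ have finite index, and let $X_\Gamma\to\Conf_n(S)$ be the corresponding cover. Let $\rho:\bar T\to\bar S$ be a branched covering such that $P$ contains the branch values and the images of the punctures of $T$. Suppose that $F:X_\Gamma\to\Conf_m(T)$ is continuous and that
\[
F(\tilde x)\subset\rho^{-1}(x\cup P)\quad\text{whenever $\tilde x$ lies over the configuration $x$.}
\]
Then we call $F_*:\Gamma\to B_m(T)$ a \emph{lifting homomorphism}. Each strand of the image braid either is a lift of a strand of the original braid or stands still over a puncture. Forgetting strands and filling punctures are examples with $\deg\rho=1$.

\begin{thm}[irreducible homomorphisms $\Gamma\to B_m(T)$]\label{main}
Let $S$ have genus at least $2$, let $\chi(T)<0$ and $m,n>0$, and let $\Gamma<B_n(S)$ have finite index. Every irreducible homomorphism $\phi:\Gamma\to B_m(T)$ either factors through a Fuchsian group or is a lifting homomorphism.
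\end{thm}

Here a Fuchsian group is a discrete subgroup of $\mathrm{PSL}_2(\R)$, possibly cyclic. This alternative occurs even for surjections, because finite index subgroups of $B_n(S)$ map onto free groups of every rank.

\begin{cor}[forgetful homomorphisms]\label{cor}
Let $S$ have genus at least $2$.
\begin{enumerate}
\item Let $\Gamma<B_n(S)$ have finite index. If an irreducible homomorphism $\Gamma\to B_m(S)$ does not factor through a Fuchsian group, then it is given by forgetting $n-m$ strands and applying a homeomorphism of $S$.
\item A homomorphism $PB_n(S)\to PB_m(S)$ whose image has finite index is a forgetful homomorphism followed by an automorphism.
\end{enumerate}
\end{cor}

For the pure braid group itself we can identify the Fuchsian quotients. This gives a statement with no hypothesis on the homomorphism.

\begin{thm}[arbitrary homomorphisms $PB_n(S)\to PB_m(T)$]\label{all}
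Let $S=\bar S-P$ have genus at least $2$, let $\chi(T)<0$, and let $\phi:PB_n(S)\to PB_m(T)$ be a homomorphism. Cut $T-\{z_1,\dots,z_m\}$ along a maximal invariant multicurve, which may be empty. Then each piece $W$ is invariant, and the action of $PB_n(S)$ on $W$ satisfies one of the following:
\begin{enumerate}
\item it has cyclic image;
\item it factors through one of the $n$ projections $PB_n(S)\to\pi_1(S)$;
\item a homeomorphism identifies it with the natural action on the surface obtained from $\bar S$ by removing some of the $n$ points and some of the points of $P$.
\end{enumerate}
These actions determine $\phi$ up to multiplication by a homomorphism into the group of multitwists along the multicurve.
\end{thm}

\begin{rem}
Theorem \ref{main} fails in genus $0$ and $1$. Take $S=\C-\{0,1\}$ with the map $(x,y)\mapsto(x,x/y)$, or an elliptic curve minus its origin with the map $(x,y)\mapsto(x,x-y)$. Each map induces an automorphism of $PB_2(S)$, which is not a Fuchsian group, and the second strand of the image depends on both original strands.
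\end{rem}

We do not classify the Fuchsian quotients of an arbitrary $\Gamma$. Chen \cite{ChenHyp} asks whether every noncyclic homomorphism from a finite index subgroup of $PB_n(S)$ to a torsion-free hyperbolic group factors through a single strand. We neither use nor settle this. A positive answer would show that the noncyclic maps in the first alternative of Theorem \ref{main} virtually depend on one strand. We also do not determine which collections of actions occur in Theorem \ref{all}.

Several earlier results are close to ours. Chen \cite{ChenHyp} answered her question for $PB_n(S)$, and for abelian covers when $S$ is closed. Bellingeri--Gon\c{c}alves--Guaschi \cite{BGG} determined when $B_n(S)$ surjects onto $B_m(S)$ for closed $S$. Kida--Yamagata \cite{KY1,KY2} showed that for closed $S$ and $n\ge2$, injections between finite index subgroups of $PB_n(S)$ are geometric. Chen--Salter \cite{CS} described the holomorphic maps between ordered configuration spaces of closed curves of genus at least two. Theorem \ref{key} below is a counterpart for finite covers of configuration spaces of generic punctured curves. For the disc, De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} classified the irreducible homomorphisms $B_n\to B_m$ with $n\ge5$.

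The proof in \cite{Chen} rests on a computation of cup products, which is not available for an arbitrary finite cover. We keep its use of finitely generated normal subgroups, which is credited there to Johnson and Salter. With this tool we show that $\phi$ either factors through a curve or has holomorphic strands, in the spirit of Gromov--Schoen \cite{GS} and Corlette--Simpson \cite{CoS}. We then let the punctures move and examine a triple collision. The obstruction found there is modelled on Keel's analysis of the first order neighbourhood of the diagonal in the square of a curve \cite{Keel}.

\section{Proof of the classification of irreducible homomorphisms}

\subsection{Forgetting strands in the target}
We begin with the standard facts that we use. The first two concern mapping class groups; see Ivanov \cite{Iv} and Handel--Thurston \cite{HT}.
\begin{itemize}
\item[(M1)] An irreducible subgroup $G<B_m(T)$ contains a pseudo-Anosov element. If $G$ is also noncyclic, then its centralizer in $B_m(T)$ is trivial, and its finite index subgroups and nontrivial normal subgroups are irreducible and noncyclic.
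\item[(M2)] A pseudo-Anosov element fixes no nontrivial nonperipheral conjugacy class in the fundamental group.
\end{itemize}

Let $X$ be a smooth connected complex quasi-projective variety. A \emph{pencil} on $X$ is a surjective morphism $u$ to a smooth curve with connected general fibre. Let $N_u<\pi_1X$ be the image of the fundamental group of a general fibre.
\begin{itemize}
\item[(P1)] The group $N_u$ is finitely generated and normal, and $\pi_1X/N_u$ is the orbifold fundamental group of the base. If $u$ and $u'$ have different general fibres, then $(u,u')$ is dominant and $N_uN_{u'}$ has finite index.
\item[(P2)] (Arapura \cite{Ar}) A positive dimensional subtorus of $\mathrm{Hom}(\pi_1X,\C^*)$ consisting of characters $\vartheta$ with $H^1(X;\vartheta)\ne0$ is pulled back from the base of a pencil. Consequently, a homomorphism from $\pi_1X$ onto a nonabelian free or surface group kills some $N_u$.
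\end{itemize}
The consequence holds because the image of $N_u$ is finitely generated, normal and of infinite index.

A pencil induces a pencil on each finite \'etale cover, and we identify the two. Call a homomorphism from $\pi_1X$ to a torsion-free group \emph{fibred} if it kills $N_u$ for a pencil $u$ on some finite \'etale cover. If the homomorphism is nontrivial, its pencil is unique by (P1). Call a homomorphism \emph{nondegenerate} if it is neither cyclic nor fibred.

For $\phi$ with values in $PB_m(T)$ and $J\subset\{1,\dots,m\}$, let $\phi_J$ be obtained by keeping only the strands in $J$, and put $z_J=\{z_j:j\in J\}$. We write $J-k$ and $J+k$ for removing and adding an index. In the next two lemmas, fix $k$ and let $F=T-\{z_j:j\ne k\}$. Conjugation embeds $PB_m(T)$ in $\Aut(\pi_1(F,z_k))$. For $G<PB_m(T)$, let $\bar G$ be its image in the mapping class group of $F$, obtained by forgetting the $k$th strand.

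\begin{lem}\label{normal}
Let $m\ge2$. Suppose that $G$ is irreducible and noncyclic and that $\bar G$ is irreducible. If $H<\pi_1F$ is a nontrivial finitely generated normal subgroup of $G$, then $H$ has finite index in $\pi_1F$.
\end{lem}
\begin{proof}
By (M1), $H$ is noncyclic. If it has infinite index, the convex core of the corresponding cover of $F$ has a finite nonempty set of closed boundary geodesics. The group $G$ permutes their classes. So a power of a pseudo-Anosov element of $\bar G$ fixes a nonperipheral class, contrary to (M2).
\end{proof}

\begin{lem}\label{forget}
Let $\phi:\pi_1X\to PB_m(T)$ be irreducible and nondegenerate, with image $G$. Then $m\ge2$, and $\bar G$ is irreducible and noncyclic.
\end{lem}
\begin{proof}
We have $m\ge2$ by (P2), so $\pi_1F$ is free. Suppose that $\bar G$ preserves a multicurve in $F$. Then $G$ acts on the associated Bass--Serre tree $\mathcal T$ of $\pi_1F$. The stabilizer of a vertex preserves a multicurve in $F-z_k$, so pseudo-Anosov elements of $G$ act hyperbolically. If $G$ preserved a line, the kernel of its action on that line would be trivial by (M1), and $G$ would be cyclic. So $G$ contains hyperbolic elements $a,b$ with different axes.

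For a characteristic finite index subgroup $\Lambda<\pi_1F$, let $G_\Lambda<G$ be the finite index subgroup acting trivially on the finite graph $\mathcal T/\Lambda$. The quotient map lifts to a map from $\mathcal T$ to the universal cover $\mathcal T_\Lambda$ of this graph. The lift is equivariant for a homomorphism
\[
\theta_\Lambda:G_\Lambda\to\pi_1(\mathcal T/\Lambda).
\]
Cyclic subgroups of $\pi_1F$ are separable, so two given edges remain distinct in $\mathcal T/\Lambda$ when $\Lambda$ is deep enough. Up to translation, an axis contains only finitely many pairs of adjacent edges. Hence, for any finite set of hyperbolic elements and deep enough $\Lambda$, the map $\mathcal T\to\mathcal T_\Lambda$ is locally injective on the subtree spanned by their axes. It is then injective on that subtree.

Applying this to $a,b$, we find $\Lambda$ such that $\theta_\Lambda$ has nonabelian image. By (P2), $\theta_\Lambda\phi$ kills some $N_u$. For $\Lambda'<\Lambda$, the restriction of $\theta_\Lambda$ factors through $\theta_{\Lambda'}$, so $\theta_{\Lambda'}\phi$ has the same pencil $u$. Each hyperbolic element has a power with nontrivial image under some $\theta_{\Lambda'}$. Thus $\phi(N_u)$ contains no hyperbolic element, and it is trivial by (M1). This contradicts nondegeneracy, so $\bar G$ is irreducible.

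Suppose now that $\bar G$ is cyclic. It is generated by a pseudo-Anosov element, and $G$ lies in the fundamental group of its mapping torus, a cusped hyperbolic manifold. A finitely generated nonelementary Kleinian group which is not cocompact has a finite index subgroup mapping onto a nonabelian free group \cite{CLR}. By (P2), there is a pencil $u$ such that $\phi(N_u)$ is normal in a finite index subgroup of $G$, with quotient not virtually cyclic. In a finitely generated $3$-manifold group, a noncyclic finitely generated normal subgroup has virtually cyclic quotient \cite{HJ}. So $\phi(N_u)$ is cyclic, hence trivial by (M1). This is again a contradiction.
\end{proof}

\begin{prop}\label{strands}
Let $\phi:\pi_1X\to PB_m(T)$ be irreducible and nondegenerate, and suppose that no $\phi_k$ is trivial. Then $\phi_J$ is irreducible and noncyclic for every nonempty $J$. Every $\phi_k$ has image of finite index in $\pi_1T$, and the pencils of the $\phi_k$ are not all equal.
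\end{prop}
\begin{proof}
Nondegeneracy of $\phi_J$ passes to larger sets $J$. By Lemma \ref{forget} and downward induction, if $\phi_J$ is nondegenerate, then $\phi_J$ and all $\phi_{J-k}$ are irreducible and noncyclic. Lemma \ref{normal} then gives:
\begin{equation}\label{star}
\text{if $\phi_J$ is nondegenerate and $\phi_{J-k}$ kills $N_u$, then $\phi_k(N_u)$ has finite index in $\pi_1T$.}
\end{equation}
Apply this to each element of a minimal nondegenerate $J$. We obtain two indices, say $1$ and $2$, such that $\phi_1,\phi_2$ have images of finite index and different pencils $u_1,u_2$.

Any set containing two indices with different pencils is nondegenerate. So for any other $k$, the maps $\phi_{\{1,k\}}$ and $\phi_{\{2,k\}}$ are noncyclic. If both were fibred, $\phi_k$ would kill $N_{u_1}N_{u_2}$ and would be trivial. So one of them is nondegenerate, and $\phi_k$ has image of finite index by \eqref{star}. Finally, every nonempty $J$ is nondegenerate or becomes so on adding $1$ or $2$. This gives the first assertion.
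\end{proof}

\subsection{A complex structure on the target}

\begin{prop}\label{holo}
Let $\phi$ be as in Proposition \ref{strands}. Then $T$ has the structure of an algebraic curve for which each $\phi_k$ is induced by a morphism $f_k:X\to T$. If $\phi_k$ and $\phi_l$ have different pencils, then $(f_k,f_l)$ is dominant and $f_k,f_l$ are nowhere equal.
\end{prop}
\begin{proof}
Let $u_k:X\to D_k$ be the pencil of $\phi_k$. As $\pi_1T$ is torsion-free, $\phi_k$ factors through $\pi_1D_k$. We get a continuous map $v:D=\bigsqcup_kD_k\to T$ such that $vu_k$ induces $\phi_k$.

Let $\Pi\to T\times T$ be the covering whose fibre over $(z,z')$ is the set of homotopy classes of paths from $z$ to $z'$. Let $\mathcal L$ be the local system of rational vector spaces with basis $\Pi$. Constant paths give a section of $\mathcal L$ over the diagonal. Its Gysin image
\[
\delta\in H^2(T\times T;\mathcal L)
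\]
vanishes on $\PConf_2(T)$. This class is a form of the homotopy intersection pairing of \cite{Tu}.

\medskip\noindent\emph{Step 1: a common quotient of the curves $D_k$.}
Let $W\subset D\times D$ be an irreducible curve, and pull $\Pi$ back to its smooth locus. If $W$ is horizontal or vertical, this covering has no finite component. Otherwise it has at most one, and that one has degree one, because finite index subgroups of $\pi_1T$ have trivial centralizer. Call $W$ \emph{good} if it has such a component. This means that its two maps to $T$ are homotopic, and the homotopy is then unique up to deformation. Goodness can be tested on a finite cover of a dense open subset. So diagonals are good, and transposes and components of composites of good correspondences are good.

There are only finitely many good curves. To see this, choose a finite cover $T'\to T$ with $b_1(T')\ge3$, and let $D'$ be its pullback to $D$. For $a\in H^1(T';\R)$, let $\omega_a$ be the first component of the pullback of $a$ in the functorial decomposition
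\[
H^1(D';\C)=H^0(\bar D',\Omega^1(\log))\oplus\overline{H^0(\bar D',\Omega^1)}.
\]
On each component of $D'$, the real linear map $a\mapsto\omega_a$ is injective. Hence, for general $a,b$, the function $r=\omega_a/\omega_b$ is nonconstant on every component. Every good curve lifts to a component of the curve $r(z)=r(z')$ in $D'\times D'$, which proves finiteness.

On a dense open subset $D^\circ$, the good curves therefore form a finite \'etale equivalence relation. Let $q:D^\circ\to Y^\circ$ be the quotient. By uniqueness, the homotopies satisfy the cocycle condition, so the $\pi_1T$-torsor defined by $v$ descends. We obtain $h:Y^\circ\to T$ with $hq\simeq v$.

\medskip\noindent\emph{Step 2: the diagonal class.}
Suppose that $u_k\ne u_l$, and let $Y_k,Y_l$ be the corresponding components of $Y^\circ$. The pullback of $\delta$ to $X$ vanishes, since $\phi_{\{k,l\}}$ takes values in $PB_2(T)$. Some locally closed surface in $X$ is finite \'etale over a dense open subset of $D_k\times D_l$. By transfer, $(v\times v)^*\delta$ vanishes on that subset. It is thus a sum of Gysin images of sections of $\mathcal L$ over curves, and only good curves contribute. Pushing forward by $q\times q$ gives
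\[
(h\times h)^*\delta=\kappa[\Delta]\quad\text{on }Y_k\times Y_l,
\]
where $\kappa\in\Q$ and $\Delta$ is the diagonal with its constant section. The right side is zero if $Y_k\ne Y_l$.

Let $T'\to T$ be a finite regular cover of positive genus, and use primes for pullbacks. Path lifting maps $\mathcal L$ to the direct image of the constant sheaf on $T'\times T'$. Hence
\[
(h'\times h')^*[\Delta_{T'}]=\kappa[\Delta']\quad\text{in }H^2(Y_k'\times Y_l';\Q).
\]
For any surface $\Sigma$, the $H^1\otimes H^1$ part of the diagonal class is a nondegenerate tensor on the subspace $H^1(\bar\Sigma)\subset H^1(\Sigma)$. Also, $h'^*$ is injective on $H^1$ on each component. So the left side is nonzero on every component of $Y_k'\times Y_l'$. It follows that $Y_k=Y_l$, that $Y_k'$ is connected, and that
\begin{equation}\label{genus}
h'^*H^1(\bar T')=H^1(\bar Y_k').
\end{equation}
Since the pencils are not all equal, $Y^\circ$ is connected. Since all these pullbacks are connected and $h_*$ has image of finite index, $h_*$ is surjective.

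\medskip\noindent\emph{Step 3: $h$ comes from a homeomorphism.}
A nontrivial nonperipheral loop in $T$ has a power with a lift that is nonzero in some $H_1(\bar T';\Q)$, by Scott's theorem on simple lifts \cite{Sc}. So by \eqref{genus}, $h$ sends each puncture loop to a trivial or peripheral loop. Fill the punctures of the first kind to get $h:Y\to T$. As $\pi_1T$ is torsion-free, $q$ extends to a morphism $D\to Y$.

Choose a tower of regular covers of $T$ whose groups have trivial intersection. The numbers of punctures of these covers, and of their pullbacks to $Y$, are $o(\text{degree})$. The genera agree by \eqref{genus}, so $\chi(Y)=\chi(T)$.

If $T$ is closed, then so is $Y$. If $T$ is punctured, then so is $Y$, because a closed surface group of genus $\gamma\ge2$ has no free quotient of rank $2\gamma-1$. By the Hopf property, $h_*$ is an isomorphism. It sends peripheral loops to peripheral loops, so by Nielsen's theorem it is induced by a homeomorphism. Identify $T$ with $Y$ and put $f_k=qu_k$.

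\medskip\noindent\emph{Step 4: $f_k$ and $f_l$ are nowhere equal.}
Suppose that the divisor $Z=\{f_k=f_l\}$ is nonempty. Passing to finite covers of $T$ and $X$, we may assume that $T$ has genus at least $2$. The map $(f_k,f_l)$ is still homotopic to a map avoiding the diagonal.

For a character $\vartheta$ of $\pi_1T$, the diagonal has a class with coefficients in $\vartheta^{-1}\boxtimes\vartheta$. Its pullback is nonzero in the cohomology with supports in $Z$, and it vanishes in the cohomology of $X$. Hence
\[
H^1(X-Z;f_k^*\vartheta^{-1}\otimes f_l^*\vartheta)\ne0
\]
for all $\vartheta$. By (P2), the forms $f_k^*\omega-f_l^*\omega$ with $\omega\in H^0(\bar T,\Omega^1)$ all vanish on the general fibre of one pencil. But two independent forms $\omega$ give a nonzero wedge product, since $(f_k,f_l)$ is dominant. This is a contradiction.
\end{proof}

\subsection{Two holomorphic maps that are nowhere equal}
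Let $C=\bar C-\{a_1,\dots,a_p\}$ be a curve of genus $g\ge2$. Call $C$ \emph{generic} if its moduli point lies in no proper subvariety defined over $\overline\Q$. Any finite diagram of varieties built over a generic curve persists under small deformations of that curve. The aim of this subsection is the following theorem.

\begin{thm}\label{key}
Let $C$ be generic, let $X\to\PConf_n(C)$ be a connected finite \'etale cover, and let $T$ be a hyperbolic curve. Suppose that the morphisms $f_1,f_2:X\to T$ are nowhere equal and that $(f_1,f_2)$ is dominant. Then there are a morphism $\rho:\bar T\to\bar C$ and indices $i\ne j$ with $\rho f_1=x_i$ and $\rho f_2=x_j$. Moreover $\rho$ is \'etale over $C$, and $\rho^{-1}(C)\subset T$.
\end{thm}

Let $\iota$ be the hyperelliptic involution if $g=2$, and the identity otherwise. The first lemma is a variant of the theorem of Hubbard and Earle--Kra \cite{EK} on sections of the Teichm\"uller curve. Its proof uses the equality case in Rauch's variational formula, as in Forni \cite{Fo}.

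\begin{lem}\label{rauch}
Let $C$ be generic and let $\pi:E\to C$ be a connected finite \'etale cover. Every nonconstant morphism $h:\bar E\to\bar C$ equals $\pi$ or $\iota\pi$.
\end{lem}
\begin{proof}
Let $\omega\ne0$ be a holomorphic form on $\bar C$, and deform $C$ in the direction of the Beltrami differential $\mu=\bar\omega/\omega$. Then $\bar E$ moves in the direction $\pi^*\mu$, and $h$ extends to a family $h_t$. For a family of holomorphic forms $\omega_t$ through $\omega$, Rauch's formula says that the derivative of the cup product $[\omega]\cdot[\omega_t]$ is $\int\omega^2\mu$. Apply this also to $h_t^*\omega_t$. Pullback multiplies cup products by $\deg h$, so
\[
\int_{\bar E}(h^*\omega)^2\,\pi^*\mu=\deg h\int_{\bar C}\omega\wedge\bar\omega=\int_{\bar E}h^*\omega\wedge\overline{h^*\omega}.
\]
With $\varphi=h^*\omega/\pi^*\omega$, this reads $\int\varphi^2|\pi^*\omega|^2=\int|\varphi|^2|\pi^*\omega|^2$. So $\varphi$ is real, hence constant. By linearity the constant is independent of $\omega$. Thus $h$ and $\pi$ have the same composite with the canonical map of $\bar C$, and the lemma follows.
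\end{proof}

Let $K_i$ be the pullback of the canonical bundle of $\bar C$ by the $i$th coordinate. Sections of fractional powers are understood to be finitely multivalued.

\begin{lem}\label{sections}
Let $B\to\PConf_N(\bar C)$ be a connected finite \'etale cover.
\begin{enumerate}
\item Let $e_i\in\Q$ satisfy $\sum e_i\le0$. If $\bigotimes K_i^{e_i}$ has a nonzero regular section on $B$, then all $e_i$ vanish and the section is constant.
\item There is no regular connection on $K_1$ in the $x_1$-direction over $B$.
\end{enumerate}
\end{lem}
In (2), a connection assigns a function $A_z$ to each local coordinate $z$ at $x_1$, subject to $A_z\,dz=A_{z'}\,dz'+d\log(dz'/dz)$.
\begin{proof}
(1) By taking powers and norms, and characteristic polynomials for the last assertion, we reduce to $B=\PConf_N(\bar C)$ and integers $e_i$. Use induction on $N$. A pole of order $c>0$ along a diagonal has a leading coefficient, which is a nonzero section on $\PConf_{N-1}(\bar C)$ of total weight $\sum e_i-c<0$. So there are no poles. The section extends to $\bar C^N$, where the claim is clear.

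(2) By averaging we reduce to $B=\PConf_N(\bar C)$. The leading coefficient of a pole of order $c$ along a diagonal is a section of total weight $1-c$. By (1), the only poles of a connection $A$ are simple poles along the diagonals $x_1=x_j$, with constant residues. Since $\deg K_{\bar C}\ne0$, some residue $r_j$ is nonzero.

Fix all coordinates except $x_1$ and $x_j$, fix $t_0\in\bar C$, and let $\eta_t=A|_{x_j=t}-A|_{x_j=t_0}$. This is a meromorphic form in $x_1$, which depends holomorphically on $t\in\bar C$ and has a moving simple pole of residue $r_j$ at $t$. Let $\omega\ne0$ be a holomorphic form. By the Cauchy--Pompeiu formula, applying $\bar\partial$ to the function $t\mapsto\int_{\bar C}\eta_t\wedge\bar\omega$ gives a nonzero multiple of $\bar\omega$. But $\bar\omega$ is not $\bar\partial$-exact.
\end{proof}

We now let the punctures move, keeping $\bar C$ fixed. Write $(a_1,\dots,a_p,x,y)$ for a point of $\PConf_{p+2}(\bar C)$, where $p\ge1$. A \emph{family} consists of:
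\begin{itemize}
\item connected finite \'etale covers $B\to\PConf_p(\bar C)$ and $\mathcal X\to\PConf_{p+2}(\bar C)$, with a compatible map $\mathcal X\to B$;
\item a smooth projective family $\mathcal D\to B$ of curves of genus at least $2$;
\item two $B$-morphisms $f_1,f_2:\mathcal X\to\mathcal D$ that are nowhere equal.
\end{itemize}
We freely replace $B$ by a finite \'etale cover.

\begin{lem}\label{spread}
In Theorem \ref{key}, suppose that $n=2$, $p\ge1$ and $T$ is closed. Then, up to passing to a commensurable cover $X$, the data $(X,T,f_1,f_2)$ form a fibre of a family.
\end{lem}
\begin{proof}
By genericity, the data extend over a finite \'etale cover of a dense open set $U\subset\PConf_p(\bar C)$. Let $\mathcal X'$ be the total space. The curve $T$ with the two points $f_1,f_2$ gives a map from $\mathcal X'$ to a moduli space. Its monodromy sends the normal subgroup $\pi_1X$ onto a finite index subgroup of $PB_2(T)$. That subgroup has trivial centralizer in the pure mapping class group, because an automorphism of a free group fixing a finite index subgroup pointwise is trivial.

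The group $\pi_1X$ injects into $PB_{p+2}(\bar C)$, so it commutes with the kernel of $\pi_1\mathcal X'\to PB_{p+2}(\bar C)$. Hence the monodromy factors through the image $G<PB_{p+2}(\bar C)$, which has finite index.

We get a multivalued $G$-equivariant holomorphic map to Teichm\"uller space, defined on the part of the universal cover of $\PConf_{p+2}(\bar C)$ that lies over $U$. On each fibre, its branches are equivariant for the same homomorphism from $\pi_1X$. A nonconstant holomorphic family of pointed curves over a curve of finite type is determined by its monodromy \cite{IS}. Restricting to curves, we see that the branches coincide.

Teichm\"uller space is a bounded domain with a negative plurisubharmonic exhaustion \cite{Kr}. By Riemann's extension theorem and the maximum principle, the map extends over the complement of $U$ with values in Teichm\"uller space. Dividing by a finite index subgroup of $G$ that preserves a level structure gives the family. It is algebraic, since its classifying map is holomorphic everywhere and algebraic on a dense open set.
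\end{proof}

Given a family, blow up $B\times\bar C^2$ along the sections $x=y=a_i$ and normalize in $\mathcal X$. We call a boundary component \emph{diagonal} if it lies over $x=y$, \emph{lateral} if it lies over $x=a_i$ or $y=a_i$, and \emph{exceptional} otherwise. After enlarging $B$, each exceptional component is a product $B\times R$. Here $R$ is a connected cover of $\mathbb P^1$ branched over $0,1,\infty$, and the coordinate on $\mathbb P^1$ is $\xi=(y-a_i)/(x-a_i)$.

The boundary of the blow-up has normal crossings. So the normalization is locally a quotient of a smooth chart obtained by extracting roots of the boundary equations. The maps $f_k$ extend to these charts, because the fibres of $\mathcal D$ contain no rational curves.

For a boundary component $W$, let $\lambda(W)\in\Q_{\ge0}$ be the order of vanishing of $f_1-f_2$ along $W$, in a fibre coordinate on $\mathcal D$. Orders are normalized so that the boundary equations of the blow-up have order $1$. Since $f_1\ne f_2$ on $\mathcal X$, the difference is locally a unit times a monomial in these equations. The next lemma is the central step.

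\begin{lem}\label{local}
Let $\mathcal R=B\times R$ be an exceptional component over $a=a_i$ on which $f_1$ and $f_2$ are equal and independent of the point of $R$. Let $W$ be another boundary component that meets $\mathcal R$ and has $\lambda(W)>0$.
\begin{enumerate}
\item If $W$ is lateral, then $\lambda(W)=\lambda(\mathcal R)$.
\item If $W$ is diagonal, then $\lambda(W)=1$ and $\lambda(\mathcal R)\le1$. Along $W$, the map $f_1$ approaches its value on $\mathcal R$ to order exactly $\lambda(\mathcal R)$ in $x-a$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\lambda=\lambda(\mathcal R)>0$, and let $s:B\to\mathcal D$ be the common value of $f_1,f_2$ on $\mathcal R$. Choose a local coordinate $z$ on $\bar C$, and write $x,y$ for $z(x)-z(a)$ and $z(y)-z(a)$. Let $w_k$ be the expression of $f_k$ in a fibre coordinate centred at $s$.

Expand in fractional powers of $x$ with $\xi=y/x\ne0,1,\infty$ fixed. The leading coefficient $c$ of $w_1-w_2$ at one such point of $R$ is a nowhere vanishing section of $s^*T_{\mathcal D/B}\otimes K_a^\lambda$ over $B$. If $w_k$ has order $\nu$, its leading coefficient at any such point, divided by $c$, is a section of $K_a^{\nu-\lambda}$. By Lemma \ref{sections}(1), $\nu\ge\lambda$ and
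\[
w_k=c(b)\,U_k(x,y)+\text{terms of higher order},
\]
where $U_k$ is algebraic, homogeneous of degree $\lambda$, and independent of $b\in B$. The function $U_k(1,\xi)$ has no poles over $\xi\ne0,\infty$, because $w_k/x^\lambda$ is holomorphic on the charts there.

\begin{claim}
Each $U_k$ is a constant multiple, possibly zero, of $x^\lambda$ or of $y^\lambda$.
\end{claim}
Suppose not, and drop the index $k$. Then $U_x$ and $U_y$ are both nonzero. The slope $\mu=\partial_xw/\partial_yw$ does not depend on the fibre coordinate on $\mathcal D$. With $\mu_0(\xi)=U_x/U_y$, it has an expansion
\[
\log\mu=\log\mu_0(\xi)+\sum_{\nu>0}m_\nu(b,\xi)\,x^\nu .
\]
At a general point of $R$, the coefficients are regular at every $b\in B$, since $c$ has no zeros.

Under affine changes of $z$, the coefficient $m_1$ transforms as a one-form. Under a change $x'=x+\epsilon x^2+\cdots$, $y'=y+\epsilon y^2+\cdots$, we have
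\[
\log\mu'=\log\mu+2\epsilon(\xi-1)x+O(x^2),\qquad \xi'=\xi+\epsilon\,\xi(\xi-1)x+O(x^2).
\]
Comparing coefficients of $x^1$ gives
\[
m_1'=m_1+\epsilon(\xi-1)\Big(2-\xi\frac{d\log\mu_0}{d\xi}\Big).
\]
If the last factor were nonzero at a general point of $R$, a constant multiple of $m_1$ would be a connection of the kind excluded by Lemma \ref{sections}(2). So $\mu_0=\gamma\xi^2$ with $\gamma\ne0$. Together with Euler's relation $xU_x+yU_y=\lambda U$, this gives
\[
U=\gamma'\Big(\frac{xy}{x+\gamma y}\Big)^{\lambda}.
\]
This has a pole over $\xi=-1/\gamma$, a contradiction. The claim follows.

Thus $U_1-U_2$ has one of the forms $c_1x^\lambda$, $c_2y^\lambda$ or $c_1x^\lambda-c_2y^\lambda$, with nonzero constants. It vanishes only over $\xi=0,1,\infty$, and its order at a point where $W$ meets $\mathcal R$ is $\lambda(W)$.

If $W$ is lateral, only the first two forms are possible, which gives (1). If $W$ is diagonal, only the third is possible. This gives $\lambda(W)=1$ and the last assertion of (2). Write $\lambda=\alpha/\beta$ in lowest terms. The ratio $U_1/U_2$ is single-valued on $R$, so $\xi^{1/\beta}$ is a function on $R$. Hence $c_1-c_2\xi^\lambda$ vanishes over $\alpha$ distinct values of $\xi\in\C^*$. All of them must equal $1$, so $\alpha=1$ and $\lambda\le1$.
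\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
\emph{Reductions.} Choose two coordinates $x,y$ with respect to which the Jacobian of $(f_1,f_2)$ is nonzero. Fix the other coordinates at generic values and regard them as punctures. There are only finitely many nonconstant maps $\bar T\to\bar C$, by the theorem of de Franchis. So the case $n=2$ gives one $\rho$ for which the required identities hold on a Zariski dense set, hence everywhere.

Once $\rho f_1=x_i$ is known, $f_1$ factors through a finite \'etale cover $E_1\to C$. Then $\rho^{-1}(C)=f_1(E_1)\subset T$, and $\rho$ is \'etale over $C$.

So let $n=2$. It is enough to show that each $f_k$ is locally a function of one coordinate. Indeed, up to order, $f_1$ and $f_2$ then factor through finite \'etale covers $x:E_1\to C$ and $y:E_2\to C$. The variety $X$ maps onto the locus $x\ne y$ in $E_1\times E_2$. So $f_1(e_1)=f_2(e_2)$ implies $x(e_1)=y(e_2)$, and this defines $\rho$.

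To prove that statement we may pass to finite covers of $T$ and $X$, fill the punctures of $T$, and remove a generic point from $C$. Thus we assume that $T$ is closed of genus at least $2$ and that $p\ge1$. Take the family given by Lemma \ref{spread}. The compactified fibre maps onto $T\times T$. So some boundary component $W$ has $\lambda(W)>0$, with $f=f_1|_W=f_2|_W$ nonconstant on the fibres of $W\to B$.

\medskip\noindent\emph{Step 1: both maps contract every exceptional curve $R$.}
Otherwise all fibres of $\mathcal D$ are dominated by one curve $R$, which is defined over $\overline\Q$. A curve has only finitely many quotients of genus at least $2$. So $T$ is defined over $\overline\Q$, and we may assume that $\mathcal D=B\times T$.

If $W$ were exceptional over $a$, then $f$ would be independent of $b$ by the theorem of de Franchis. The leading coefficient of $f_1-f_2$ would then trivialize $K_a^{\lambda(W)}$ on $B$, contrary to Lemma \ref{sections}(1).

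So $W$ lies over the locus where exactly two of the $p+2$ points collide. Since $\mathcal D$ is a product, we may rename these two points $x,y$ and regard all the others as punctures. Add one more puncture $a$, on which $f_1,f_2$ do not depend. In the resulting family, $W$ gives a diagonal component. It meets an exceptional component over $a$, which satisfies the hypothesis of Lemma \ref{local} because $f_1,f_2$ do not depend on $a$. Hence $\lambda(W)=1$.

The open part of the original $W$ is a finite \'etale cover of $\PConf_{p+1}(\bar C)$. On it, the leading coefficient of $f_1-f_2$ gives an isomorphism $f^*K_T\cong K_x$. The derivative of $f$ in any other coordinate $t$ is then a section of $K_t\otimes K_x^{-1}$, so it vanishes. The derivative in $x$ is a constant, which is nonzero. Thus a finite \'etale cover of $\bar C$ is also a finite \'etale cover of $T$. Then $\bar C$ is defined over $\overline\Q$, contrary to genericity.

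\medskip\noindent\emph{Step 2: $W$ is diagonal.}
By Step 1, $W$ is not exceptional, and Lemma \ref{local} applies to every exceptional component that meets it. Suppose that $W$ lies over $x=a_i$, the case $y=a_i$ being the same. On a fibre of $W$, the coefficient of $(x-a_i)^{\lambda(W)}$ in $f_1-f_2$ is a nonzero finitely multivalued section of $f^*K_T^{-1}$. It can have poles only where $W$ meets an exceptional component $\mathcal R$. Its order there is $\lambda(\mathcal R)-\lambda(W)=0$. This is impossible, because $f^*K_T^{-1}$ has negative degree.

So $W$ is diagonal, and $\lambda(W)=1$. As in Step 1, $\partial f/\partial x$ is a nonzero constant section on the open part of $W$. Let $\bar E$ be a component of a fibre of $W$, with its map $\pi:\bar E\to\bar C$. We have shown that $\pi$ and $f:\bar E\to T$ are both unramified at points over $C$. At the remaining points, the ramification index of $f$ is at most that of $\pi$, by Lemma \ref{local}(2).

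\medskip\noindent\emph{Step 3: the fibres of $f$.}
Let $\Sigma$ be a component of the normalization of $\bar E\times_T\bar E$. It has two maps $\pi_1,\pi_2:\Sigma\to\bar C$, of the same degree $d$. Move one puncture $a_i$ in a small disc. By genericity, $\Sigma$ moves in a smooth family with constant ramification data. On the total space, consider the Jacobian $d\pi_1\wedge d\pi_2$. Its restriction to a fibre is a section of a line bundle of degree
\[
\deg K_\Sigma-2d(2g-2)=r-d(2g-2),
\]
where $r$ is the total ramification of $\pi_1$.

Let $\sigma\in\Sigma$ have ramification index $\ell$ for $\pi_1$, and suppose that $\pi_1(\sigma)\ne a_i$. Then the Jacobian vanishes to order at least $\ell-1$ at $\sigma$, for one of two reasons.
\begin{itemize}
\item If $\pi_1(\sigma)=a_j$ with $j\ne i$, then $\pi_1-a_j$ is the $\ell$th power of a local coordinate on the total space.
\item If $\pi_1(\sigma)\in C$, then $\Sigma\to T$ has index $\ell$ at $\sigma$. By Step 2, $\pi_2$ has index at least $\ell$ there.
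\end{itemize}
The points over $a_i$ contribute less than $d$ to $r$. So the Jacobian has more than $r-d$ zeros on each fibre. This exceeds the degree, so the Jacobian vanishes identically.

The image of $\Sigma$ in $\bar C\times\bar C$ therefore does not change when the punctures move. Its branches are \'etale over both factors at all points of $C\times C$. Moving the punctures, we see that its normalization is \'etale over $\bar C$. By Lemma \ref{rauch}, $\pi_2=\pi_1$ or $\pi_2=\iota\pi_1$.

\medskip\noindent\emph{Step 4: conclusion.}
By Step 3, the map $\bar E\to\bar C/\langle\iota\rangle$ factors through $f$. If $g=2$, the resulting map $T\to\mathbb P^1$ has index exactly $2$ at every point over the six branch values, since the Weierstrass points lie in $C$. So in every genus, after replacing $T$ and $X$ by \'etale covers, there is a nonconstant map $\rho_0:T\to\bar C$.

Suppose that $f_k$ depends on $x$. Fix $y$ at a generic value and apply Lemma \ref{rauch} to $C-\{y\}$. It gives $\rho_0f_k=x$ or $\rho_0f_k=\iota x$. So $f_k$ is locally independent of $y$, as required.
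\end{proof}

\subsection{Recovering a braid from its strands}
A braid is not determined by its individual strands. We show that the homomorphisms we consider are.

\begin{prop}\label{assemble}
Let $X\to\PConf_n(C)$ be a connected finite \'etale cover, put $\Gamma=\pi_1X$, and let $\phi:\Gamma\to PB_m(T)$ be as in Proposition \ref{strands}. Let $\rho:\bar T\to\bar C$ be \'etale over $C$, with $\rho^{-1}(C)\subset T$. Suppose that each $\phi_k$ is induced by a map $f_k$ with $\rho f_k=x_{i(k)}$. Then $(f_1,\dots,f_m)$ takes values in $\PConf_m(T)$ and induces $\phi$ up to conjugacy.
\end{prop}
\begin{proof}
We prove the statement for $f_J=(f_k)_{k\in J}$ and $\phi_J$ by induction on $|J|$. The case $|J|=1$ is given. Call $J$ \emph{mixed} if $i(k)$ is not constant on $J$. The full set is mixed, since the pencils are not all equal. For each cardinality we treat the mixed sets first. Note that two of the maps $f_k$ agree either everywhere or nowhere.

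\medskip\noindent\emph{Case 1: $J$ is mixed.}
By induction the maps $f_k$ with $k\in J$ are distinct, so $\psi=(f_J)_*$ is defined. Choose $k\in J$ and put $x=x_{i(k)}$. Let $y$ be another coordinate lifted by a strand of $J$, and let $L\subset J$ be the set of strands lifting $y$. Put $F=T-z_{J-k}$ and
\[
Q=\ker\big(\pi_1(F,z_k)\to\pi_1(F\cup z_L,z_k)\big).
\]

By induction we may conjugate so that $\phi_J$ and $\psi$ agree after forgetting $k$. They are also conjugate after forgetting $L$. By (M1), the conjugating element becomes trivial on forgetting $k$, so it lifts to $\pi_1F$. Hence we may assume that they also agree after forgetting $L$. Then $\Gamma$ acts on the set $Q$ by
\[
\gamma\cdot q=\phi_J(\gamma)\,q\,\psi(\gamma)^{-1},
\]
and we need a fixed point. Equivalently, we need a section of the corresponding covering of $X$.

Let $E\subset X$ be a component of a fibre on which only $x$ varies. Let $\alpha$ be a simple loop based at $y$ which is nonseparating in $\bar C$ and avoids the punctures and the other fixed coordinates.

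\begin{claim}
Let $U\subset E$ be a connected open set on which $x\notin\alpha$. If $H=\pi_1U$ has nonabelian image in $\pi_1\bar C$, then $H$ has exactly one fixed point in $Q$.
\end{claim}
Move the base point into $U$. Take thin annuli around the components of $\rho^{-1}(\alpha)$ that meet $z_L$, and let $c\subset F$ be their boundary. The complementary pieces are punctured annuli and surfaces of positive genus. Let $\mathcal T$ be the Bass--Serre tree of $c$. Then $\mathcal T/Q$ is the Bass--Serre tree of the same curves in $F\cup z_L$.

The group $H$ acts on $\mathcal T$ through $\phi_J$ and through $\psi$, and the two actions agree on $\mathcal T/Q$. If a braid fixes an edge of either tree, its $k$th strand normalizes the infinite cyclic image of the edge group in $\pi_1T$. Since $\phi_k(H)$ contains a nonabelian free group, $H$ preserves no edge and no line in either tree. In particular, each action has at most one fixed vertex.

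The group $\psi(H)$ fixes the vertex $v_0$ given by the piece containing $z_k$. The group of this vertex meets $Q$ trivially.

We show that $\phi_J(H)$ also fixes a vertex. Let $a\in\Gamma$ be a nontrivial power of the braid that pushes $y$ along $\alpha$. It commutes with $H$. The automorphism $\phi_J(a)$ of $\pi_1F$ represents a multitwist with nonzero exponent on every curve of $c$. It is elliptic, since otherwise $H$ would preserve its axis. It acts on the group of a fixed vertex by an inner automorphism, which is trivial if two edges at that vertex are fixed. It cannot be trivial on two adjacent vertex groups, as the twisting between them is nonzero. So its fixed set is bounded, and $\phi_J(H)$ fixes a vertex $v$.

The vertices $v$ and $v_0$ have the same image in $\mathcal T/Q$. So $v=qv_0$ for a unique $q\in Q$. For $\gamma\in H$ and $q'\in Q$, we have $(\gamma\cdot q')v_0=\phi_J(\gamma)q'v_0$. Hence $q$ is the unique fixed point of $H$, which proves the claim.

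Now choose two such loops $\alpha_1,\alpha_2$ that cross at $y$ and are otherwise disjoint. The sets $\{x\notin\alpha_1\}$ and $\{x\notin\alpha_2\}$ cover $E$. Since $g\ge2$, the claim applies to their components and to the components of their intersection. The unique sections over these sets glue, so $\pi_1E$ has exactly one fixed point in $Q$. As $\pi_1E$ is normal in $\Gamma$, this point is fixed by $\Gamma$.

\medskip\noindent\emph{Case 2: all strands of $J$ lift the same coordinate $x$, and $|J|\ge2$.}
Let $N=\Gamma\cap\ker x_*$, which is finitely generated, and let $k\in J$. By induction $\phi_{J-k}$ and $\phi_k$ kill $N$. By Lemma \ref{normal}, so does $\phi_J$.

Choose a strand $j$ lifting another coordinate. The maps $f_k,f_j$ and the remaining coordinates make $X$ a finite \'etale cover of a dense open subset of $\rho^{-1}(C)^2\times C^{n-2}$. Take the boundary of a thin tube around the open part of the divisor $f_j=f_k$, and let $M\subset X$ be a component of its preimage. The image $H$ of $\pi_1M$ has a central element $\tau\in N$, along which $f_j$ winds around $f_k$. Since $x_*(H)$ has finite index in $\pi_1C$, the group $NH$ has finite index in $\Gamma$. So $\phi_J(H)$ contains a pseudo-Anosov element.

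The element $\phi_{J+j}(\tau)\in\pi_1(T-z_J,z_j)$ commutes with $\phi_{J+j}(H)$, so it is trivial or peripheral by (M2). By Case 1 for $\{j,k\}$, it survives in $\pi_1(T-z_k)$ and dies in $\pi_1T$. It is therefore a nonzero power of a loop around $z_k$. In particular it dies in $\pi_1(T-z_{k'})$ for $k'\in J-k$. By Case 1 for $\{j,k'\}$, this shows that $f_{k'}\ne f_k$. As $k$ was arbitrary, $f_J$ takes values in the configuration space.

As a mapping class, $\phi_{J+j}(\tau)$ is a power of the twist about a disc containing just $z_j$ and $z_k$. So $\phi_{J+j}(H)$ preserves this disc, and forgetting $j$ or forgetting $k$ gives conjugate homomorphisms on $H$. By Case 1, the second of these is induced by $f_{J-k+j}$, which is homotopic to $f_J$ on $M$. Thus, after conjugation, $\phi_J$ and $(f_J)_*$ agree on $H$. Both kill $N$, so they agree on a finite index normal subgroup. Its image has trivial centralizer, so they agree on $\Gamma$.
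\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Identify $S$ with a generic curve $C$. Let $\Gamma_0=\Gamma\cap PB_n(S)\cap\phi^{-1}(PB_m(T))$, and let $X$ be the corresponding cover. If $\phi(\Gamma_0)$ is cyclic, then so is the torsion-free group $\phi(\Gamma)$, and we are done.

Suppose that $\phi|_{\Gamma_0}$ is noncyclic and fibred. Its pencil $u$ may be taken on a Galois cover of $X_\Gamma$. By uniqueness the deck group preserves $u$, so it acts on the base orbifold, which is hyperbolic. Thus $\Gamma/N_u$ maps onto a Fuchsian group with finite kernel. Since $B_m(T)$ is torsion-free, $\phi$ factors through that Fuchsian group.

Suppose finally that $\phi|_{\Gamma_0}$ is nondegenerate. We show by induction on $m$ that it is a lifting homomorphism. If some $\phi_k$ is trivial, the image lies in $PB_{m-1}(T-z_k)$. We apply the inductive hypothesis there and add the stationary strand $z_k$.

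Otherwise Proposition \ref{holo} gives morphisms $f_k$, and Theorem \ref{key} applies to each pair with different pencils. The equation $\rho f_k=x_i$ determines both $i$ and $\rho$, so all these pairs give the same $\rho$. Proposition \ref{assemble} completes the induction.

It remains to descend from $\Gamma_0$ to $\Gamma$. Since $\phi$ is defined on $\Gamma$, the deck group of $X\to X_\Gamma$ permutes the homotopy classes of the $f_k$. A nonconstant morphism to a hyperbolic curve is determined by its homotopy class. So the unordered tuple $\{f_1,\dots,f_m\}$ descends to a map $F:X_\Gamma\to\Conf_m(T)$. The homomorphisms $F_*$ and $\phi$ agree on the normal subgroup $\Gamma_0$, whose image has trivial centralizer. Hence they are equal.
\end{proof}

\section{Homomorphisms from $PB_n(S)$}
In this section $S$ has genus at least $2$. The following lemma is due to Chen \cite{Chen,ChenHyp} for torsion-free targets. We allow torsion, using her idea of exploiting cyclic centralizers.

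\begin{lem}\label{fuchsian}
A homomorphism $\psi$ from $PB_n(S)$ onto a nonelementary Fuchsian group factors through one of the projections to $\pi_1(S)$.
\end{lem}
\begin{proof}
For each of the $n$ points $x$, let $G_x$ be the normal subgroup of braids in which only $x$ moves. The kernel of the projection given by $x$ is generated by the groups $G_y$ with $y\ne x$. So it suffices to show that at most one $G_x$ has nontrivial image. Suppose that $G_x$ and $G_y$ both do. Their images are normal, hence noncyclic. Let $S'$ be $S$ with the other $n-2$ points removed.

The group $G_x$ is generated by nonseparating simple loops. Choose such a loop $\alpha$ with $\psi(\alpha)\ne1$, and let $Z$ be the centralizer of $\psi(\alpha)$. This group is cyclic, and it is the centralizer of each of its nontrivial elements. The group $\pi_1(S'-\alpha,y)$ commutes with $\alpha$, so it maps into $Z$. Its image is nontrivial, since together with one more element it generates $G_y$.

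As $S'-\alpha$ has positive genus, it contains a nonseparating simple loop $\beta_1$ based at $y$ with $\psi(\beta_1)\ne1$. Choose a simple loop $\beta_2\subset S'-\alpha$ that crosses $\beta_1$ at $y$ and is otherwise disjoint from it. Replacing $\beta_2$ by its twist along $\beta_1$ if necessary, we may assume that $\psi(\beta_2)\ne1$. Then both groups $\pi_1(S'-\beta_i,x)$ map into $Z$. They generate $G_x$ by van Kampen's theorem, so $\psi(G_x)$ is cyclic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A branched covering $\bar S\to\bar S$ has degree one. It sends the punctures into $P$, hence onto $P$. So a lifting homomorphism has no stationary strands, and it has the stated form.

(2) If the homomorphism does not factor through a Fuchsian group, apply (1). Otherwise it factors through a projection to $\pi_1(S)$, by Lemma \ref{fuchsian}. A finite index subgroup of $PB_m(S)$ has first Betti number at least $m\,b_1(S)$, so $m=1$. A proper finite index subgroup of $\pi_1(S)$ has first Betti number greater than $b_1(S)$. So the induced endomorphism of $\pi_1(S)$ is surjective, and it is an automorphism by the Hopf property.
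\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
A pure braid that preserves a multicurve preserves each of its curves, together with its two sides. Indeed, a curve bounding a disc in $T$ is singled out by the marked points in that disc. The other curves fall into families that are parallel in $T$, and an isotopy of $T$ preserves each family and its linear order. Hence each piece $W$ is invariant.

Let $W'$ be obtained from $W$ by filling its marked points, and by filling each boundary curve that bounds a disc of $T$ disjoint from $W$. If $\chi(W')<0$, then $W'$ is an essential subsurface of $T$. A homeomorphism that preserves $W'$ and is isotopic to the identity of $T$ induces the trivial mapping class of $W'$. So the action on $W$ takes values in some $PB_k(W')$. If $\chi(W')\ge0$, then $W$ is planar, and its pure mapping class group is $PB_k(\C-\{0,1\})$ for some $k$.

In both cases, the action is trivial if $k=0$, and otherwise it is irreducible by maximality of the multicurve. Apply Theorem \ref{main}. If the action factors through a Fuchsian group, we obtain (1) or (2) by Lemma \ref{fuchsian}. Otherwise it is a lifting homomorphism with a moving strand. That strand lifts a projection $\PConf_n(S)\to S$, which is surjective on fundamental groups. So $\rho$ has degree one, and we obtain (3).

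Finally, mapping classes that preserve all the curves with their sides and act trivially on every piece are multitwists. These commute with the image of $\phi$, which gives the last assertion.
\end{proof}

\end{document}
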